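# Groupoid decompositions of unbounded multiplicity and operator K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oyono-Oyono proved that K-theory isomorphisms of crossed products pass from a family of subgroupoids to any groupoid built from it by iterated two-piece decompositions. We replace two-piece decompositions by slowly varying maps into normed spaces of arbitrary finite dimension. This allows covers of subexponential multiplicity, and the result fails for exponential multiplicity. We also obtain the conclusion in E-theory and, for étale groupoids, remove the γ-element from the Baum–Connes permanence theorem. A uniform version of the argument proves the coarse Baum–Connes conjecture for bounded geometry spaces that coarsely embed into a Banach space with Property (H).

## 1. Introduction

Throughout, $G$ is a locally compact Hausdorff groupoid with a Haar system and unit space $X$. No countability is assumed unless stated. A *family* is a set of open subgroupoids of $G$, always taken to contain the empty one.

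### Known results

The main theorem of [OO] is the following. Let $\mathcal D$ be a family of relatively clopen subgroupoids, closed under passing to relatively clopen subgroupoids. Suppose $G$ has finite decomposition complexity over $\mathcal D$, that is, $G$ is obtained from $\mathcal D$ by iterating decompositions into two pieces. If a $G$-homomorphism $A\to B$ induces isomorphisms $K_*(A\rtimes_rH)\to K_*(B\rtimes_rH)$ for all $H\in\mathcal D$, then it does so for $G$. A permanence theorem for the Baum–Connes conjecture follows when $G$ has a γ-element.

Willett [Wi] proved a related vanishing theorem for general C\*-algebras, which involves no clopenness condition. Willett and Yu [WY2] proved permanence of the UCT for nuclear algebras. Both results also use two pieces.

Covers of growing multiplicity have been treated when the pieces are bounded [Oz, WWZZ]. Those arguments prove amenability, so they do not apply to a general family $\mathcal D$.

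The coarse Baum–Connes conjecture is known for bounded geometry spaces that coarsely embed into Hilbert space [Yu] or into $\ell^q$ with $q<\infty$ [WXYZ]. For general Banach spaces with Property (H) of Kasparov and Yu [KY], only injectivity of the assembly map was known [CWY], to my knowledge.

### New results

A *gauge* on a real normed space $V$ of finite dimension $n\ge1$ is a continuous map $\psi:V\to\mathbb R^n$ such that:

- $|\psi|\le1$ everywhere, and $|\psi(v)|=1$ for $\|v\|\ge1$, where $|\cdot|$ is the Euclidean norm;
- $\psi$ has Brouwer degree $\pm1$ at $0$ on the open unit ball.

For $w\in V$ put
$$\omega_\psi(w)=\sup\{|\psi(v+tw)-\psi(v)|: v\in V,\ |t|\le1\}.$$
For example, if $V$ is Euclidean, the nearest-point retraction onto the unit ball is a gauge with $\omega_\psi(w)\le|w|$, in every dimension.

**Definition.** An open subgroupoid $H$ is *Bott decomposable over $\mathcal D$* if for every compact $K\subseteq H$ and every $\varepsilon>0$ there are a gauged space $(V,\psi)$ and a continuous map $\xi:r(K)\cup s(K)\to V$ such that:

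- **(B1)** $\omega_\psi(\xi(r\gamma)-\xi(s\gamma))\le\varepsilon$ for all $\gamma\in K$;
- **(B2)** for each closed ball $B\subseteq V$ of radius $2$, the set $\{\gamma\in K:\xi(r\gamma),\xi(s\gamma)\in B\}$ lies in some $H'\in\mathcal D$ with $H'\subseteq H$.

There is no bound on $\dim V$. Let $\overline{\mathcal D}$ be the smallest family that contains $\mathcal D$ and every open subgroupoid that is Bott decomposable over $\overline{\mathcal D}$.

**Theorem A.** *Let $\mathcal D$ be a family closed under pairwise intersections, and suppose $G\in\overline{\mathcal D}$.*

1. *If a $G$-homomorphism $f:A\to B$ induces isomorphisms $K_*(A\rtimes_rH)\to K_*(B\rtimes_rH)$ for all $H\in\mathcal D$, then it induces an isomorphism $K_*(A\rtimes_rG)\to K_*(B\rtimes_rG)$.*
2. *If $A\rtimes_rG$ is separable, it lies in the localizing subcategory of E-theory generated by the algebras $A\rtimes_rH$, $H\in\mathcal D$. In particular, if these satisfy the UCT and $A\rtimes_rG$ is nuclear, then $A\rtimes_rG$ satisfies the UCT.*
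3. *Let $G$ be second countable and étale, and let $A$ be separable. If every $H\in\mathcal D$ satisfies the Baum–Connes conjecture with coefficients in $A$, then so does $G$. No γ-element is needed.*

The next theorem compares our hypothesis with that of [OO]. Call a compact set $K\subseteq H$ *symmetric* if $K=K^{-1}$ and $s(K)\subseteq K$. Write $K^R$ for its $R$-fold product. A *$(K,R,m)$-cover of $H$* is a finite collection of groupoids $H_i\in\mathcal D$ contained in $H$ such that:

- each set $K^R\cap s^{-1}(x)$, $x\in s(K)$, lies in some $H_i$;
- each unit belongs to at most $m$ of the $H_i$.

**Theorem B.**

1. *Suppose that for every symmetric compact $K\subseteq H$ and every $\varepsilon>0$ there is a $(K,R,m)$-cover with $\log(2m)\le\varepsilon R$. Then $H$ is Bott decomposable over $\mathcal D$.*
2. *This growth rate is sharp. There are $G$ and an intersection-closed $\mathcal D$ for which the conclusion of Theorem A(1) fails, although for all $K$ and $R$ there is a $(K,R,m)$-cover of $G$ with $\log(2m)\le c_KR$.*
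3. *Every amenable principal étale groupoid is Bott decomposable over its relatively compact open subgroupoids. So is the groupoid $F_2\ltimes\widehat{F_2}$ of the free group acting on its profinite completion, which does not have finite decomposition complexity over that family.*

A decomposition in the sense of [OO], at the order $K^R$, is a $(K,R,2)$-cover. The families used in [OO] are closed under intersections. Hence Theorems A(1) and B(1) contain the main theorem of [OO], and B(3) shows that our hypothesis is strictly weaker.

**Theorem C.** *The coarse Baum–Connes conjecture holds for every discrete metric space of bounded geometry that coarsely embeds into a Banach space with Property (H).*

Such Banach spaces include the Schatten classes $S_p$, $1\le p<\infty$ [KY]. They also include all separable infinite-dimensional Banach spaces whose unit sphere embeds uniformly into Hilbert space [CWZ].

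### Method

We translate a Bott element on $V$ by $\xi$. The translated element lives in a field of subalgebras over $V$, and that field is analysed by ordinary exact sequences. Estimates are needed only for the Bott element, where they are independent of the dimension.

Bott elements with moving base points, and their inductive limits, come from [HKT, Yu, KY]. The Mazur map is used in this context in [KY, WXYZ]. A degree argument with translated sphere maps appears in [B+].

## 2. Two lemmas

**Products of gauges.** Given gauges $\psi$ on $V$ and $\psi'$ on $V'$, give $V\oplus V'$ the maximum norm. Compose $\psi\times\psi'$ with the nearest-point retraction onto the Euclidean unit ball. Degrees multiply, so this is a gauge $\psi''$, and
$$\omega_{\psi''}(w,w')\le\omega_\psi(w)+\omega_{\psi'}(w').\tag{1}$$
Taking $V'=\mathbb R$ and replacing $\xi$ by $(\xi,0)$, we may always assume that $\dim V$ is even.

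Let $S=C_0(\mathbb T\setminus\{1\})$. Write $\tau_w$ for translation of functions on $V$, so $(\tau_wg)(v)=g(v-w)$.

**Lemma 1.** *Let $(V,\psi)$ be a gauged space of even dimension.*

(a) *There are a projection $q\in M_k$ and a continuous projection-valued map $p:V\to M_k$ such that $p(v)=q$ for $\|v\|\ge1$, the class $[p]-[q]$ generates $K_0(C_0(V))$, and $\|\tau_wp-p\|\le2\omega_\psi(w)$.*

(b) *There is a $*$-homomorphism $b:S\to C_0(V,M_k)\otimes S$ that induces an isomorphism in K-theory and whose values vanish for $\|v\|\ge1$. Given a C\*-algebra $F$, an element $g\in F\otimes S$ and $\eta>0$, there is $\varepsilon>0$, independent of $(V,\psi)$, such that*
$$\omega_\psi(w)\le\varepsilon\ \Longrightarrow\ \|\tau_w(\mathrm{id}\otimes b)(g)-(\mathrm{id}\otimes b)(g)\|\le\eta .$$

*Proof.* (a) Let $n=\dim V$, and let $c:\mathbb R^{n+1}\to M_k$ be an irreducible self-adjoint Clifford representation. Thus $c$ is linear and $c(y)^2=|y|^2$. The map $y\mapsto(1+c(y))/2$ is the Bott projection on the $n$-sphere. The map
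$$\kappa(y)=\bigl(\cos\pi|y|,\ \sin(\pi|y|)\,y/|y|\bigr)$$
from the unit ball of $\mathbb R^n$ to that sphere is $\pi$-Lipschitz and collapses the boundary to a point. So $\kappa\psi$ has degree $\pm1$ on the one-point compactification $V^+$. Take $p=(1+c\kappa\psi)/2$.

(b) Put
$$u(v,z)=(1+(z-1)p(v))(1+(\bar z-1)q),\qquad b(f)=f(u).$$
The unitary $u$ equals $1$ if $z=1$ or $\|v\|\ge1$. Its class is the image of $[p]-[q]$ under Bott periodicity, so $b$ is a K-theory isomorphism. For $g=y\otimes(z^j-1)$, the norm in question is at most $4|j|\,\|y\|\,\omega_\psi(w)$. Such elements span a dense subspace and $*$-homomorphisms are contractive, which gives the last assertion. ∎

In this section and the next, $\mathcal T$ denotes one of two kinds of class:

- **case (K):** the class of all C\*-algebras with zero K-theory;
- **case (E):** a localizing subcategory of the E-theory category of separable C\*-algebras.

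In both cases $\mathcal T$ is closed under suspensions, extensions and countable $c_0$-sums. It is also closed under tensoring with a separable nuclear algebra that is KK-equivalent to $S$. In case (E) it is closed under retracts, as every localizing subcategory is.

A *cubulation* of $V$ is the image of the unit cube decomposition of $\mathbb R^n$ under a linear isomorphism. Suppose we are given C\*-subalgebras $B(v)\subseteq B$, for $v\in V$, such that $B(v)\subseteq B(v')$ whenever $v$ lies in the closure of the open cell containing $v'$. In particular $B(v)$ has a constant value $B_\sigma$ on each open cell $\sigma$. The *cellular algebra* with these fibres is
$$\{g\in C_0(V,B): g(v)\in B(v)\text{ for all }v\}.$$

**Lemma 2.** *A cellular algebra whose fibres lie in $\mathcal T$ lies in $\mathcal T$.*

*Proof.* Let $I_j$ be the ideal of functions vanishing on all cells of dimension less than $j$. Restriction gives a homomorphism
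$$I_j\to\bigoplus_{\dim\sigma=j}C_0(\sigma,B_\sigma)$$
with kernel $I_{j+1}$.

To see that it is onto, choose lattice coordinates with $\sigma=(0,1)^j\times\{0\}$. Extend $g\in C_0(\sigma,B_\sigma)$ by
$$(v',v'')\mapsto g(v')\max(0,1-\|v''\|_\infty),$$
with value zero if $v'\notin(0,1)^j$. The extension is nonzero only on cells whose closure contains $\sigma$. So it belongs to $I_j$ and vanishes on the other $j$-cells. The range therefore contains every summand, and it is closed.

Since $I_0$ is the whole algebra and $I_{n+1}=0$, the lemma follows. ∎

## 3. Proof of Theorem A

Fix a $G$-algebra $A$ and write $C_H=A\rtimes_rH$ and $C=C_G$. For an open subgroupoid $H$, the algebra $C_H$ is the closure in $C$ of the continuous sections with compact support in $H$ [OO, §3.3]. A compactly supported section $a$ satisfies
$$\|a\|\le\|a\|_I:=\sup_x\max\Bigl(\int\|a(\gamma)\|\,d\lambda^x(\gamma),\ \int\|a(\gamma^{-1})\|\,d\lambda^x(\gamma)\Bigr).$$
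For a nuclear algebra $Q$ with trivial action, $(A\otimes Q)\rtimes_rH=C_H\otimes Q$.

**Proposition 3.** *Let $G$ be Bott decomposable over an intersection-closed family $\mathcal D$, with $C_H\in\mathcal T$ for all $H\in\mathcal D$. In case (E), assume that $C$ is separable. Then $C\in\mathcal T$.*

*Proof.* Let $a_1,a_2,\dots$ be compactly supported sections that form a dense subset of a C\*-subalgebra $C'\subseteq C$. Let $\iota:C'\to C$ be the inclusion. In case (E), take $C'=C$. In case (K), every K-theory class of $C$ comes from some such $C'$, so it suffices to prove $\iota_*=0$.

Put $K_j=\bigcup_{i\le j}\operatorname{supp}a_i$, and choose a dense sequence $f_1,f_2,\dots$ in $S$.

**Step 1: an iterated Bott map.** We choose even-dimensional data $(V_j,\psi_j,\xi_j)$ for $(K_j,\varepsilon_j)$ inductively. Let $b_j:S\to F_j\otimes S$, with $F_j=C_0(V_j,M_{k_j})$, be given by Lemma 1. Put
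$$\beta_0=\mathrm{id}_S,\qquad\beta_j=(\mathrm{id}\otimes b_j)\beta_{j-1}:S\to F_1\otimes\dots\otimes F_j\otimes S.$$
The map $\beta_{j-1}$ is known before $\varepsilon_j$ is chosen. By Lemma 1(b) we can therefore choose $\varepsilon_j$ so that
$$\|\tau_w\beta_j(f_l)-\beta_j(f_l)\|\le1/j\qquad(l\le j,\ w\in V_j,\ \omega_{\psi_j}(w)\le\varepsilon_j).\tag{2}$$
Extend each $\xi_j$ to a compactly supported continuous map on $X$.

Let $\mathcal A$ be the inductive limit of the algebras $F_1\otimes\dots\otimes F_j\otimes S$, and let $\beta:S\to\mathcal A$ be the limit map. The algebra $\mathcal A$ is nuclear and lies in the bootstrap class. Since $\beta$ is a K-theory isomorphism, it is a KK-equivalence.

The later connecting maps do not affect the earlier tensor factors. Hence the spaces $V_j$ act on $\mathcal A$ by commuting continuous translation actions, and
$$\mathcal A=C_0(V_n)\otimes Q_n=C_0(V_{n-1}\times V_n)\otimes Q_n',$$
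where $Q_n$ and $Q_n'$ are nuclear and KK-equivalent to $S$. As a function on $V_n$, each $\beta(f)$ vanishes for $\|v\|\ge1$.

**Step 2: moving the base point.** Choose continuous functions $c_j:[1,\infty)\to[0,1]$ equal to $1$ on $[j,j+1]$ and to $0$ outside $(j-1,j+2)$. For $\mu\in[0,1]$ and $t\ge1$, define a $*$-homomorphism $\beta_{\mu,t}:S\to C_b(X)\otimes\mathcal A$ by
$$\beta_{\mu,t}(f)(x)=\tau_{\mu\sum_jc_j(t)\xi_j(x)}\,\beta(f).$$
It depends continuously on $(\mu,t)$ in the point-norm topology.

For $g\in C_b(X)\otimes\mathcal A$, the commutator $[g,a_i\otimes1]$ is the section
$$\gamma\mapsto a_i(\gamma)\otimes\bigl(g(r\gamma)-g(s\gamma)\bigr).$$
For $t\in[n,n+1]$, only $j=n-1,n,n+1$ contribute to $\beta_{\mu,t}$. So (B1) and (2) give
$$\|[\beta_{\mu,t}(f_l),a_i\otimes1]\|\le\frac{3\|a_i\|_I}{n-1}\qquad(i,l\le n-1).$$
By density, $\beta_{\mu,t}(S)$ and $C'$ commute asymptotically as $t\to\infty$, uniformly in $\mu$.

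Put
$$D=C\otimes\mathcal A,\qquad J=C_0((1,\infty),D),\qquad M=\{m\in C_b([1,\infty),D):m(1)=0\}.$$
Identify $M/J$ with the bounded continuous $D$-valued functions modulo those vanishing at infinity. We obtain $*$-homomorphisms
$$\Phi_\mu:C'\otimes S\to M/J,\qquad a\otimes f\mapsto[\,t\mapsto\beta_{\mu,t}(f)(a\otimes1)\,].$$

Pull back the extension $0\to J\to M\to M/J\to0$ along $\Phi_\mu$. Let $\partial_\mu:\Sigma(C'\otimes S)\to J$ be the boundary morphism of the resulting extension, where $\Sigma$ denotes suspension. It is an E-theory morphism in case (E) and a map on K-theory in case (K).

The commutation is uniform in $\mu$, so all these extensions are evaluations of a single extension by $J\otimes C[0,1]$. Hence $\partial_1=\partial_0$. For $\mu=0$ we have the mapping cone extension of $\iota\otimes\beta$. Therefore, identifying $J$ with $\Sigma D$,
$$\partial_1=\pm\Sigma(\iota\otimes\beta).\tag{3}$$

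**Step 3: $\partial_1$ factors through an algebra in $\mathcal T$.** Cubulate $V_n$ by closed cubes $\square$ of diameter at most $1$. By (B2), choose $H_\square\in\mathcal D$ containing every $\gamma\in K_n$ for which $\xi_n(r\gamma)$ and $\xi_n(s\gamma)$ both lie within distance $1$ of $\square$. Put
$$H_n(v)=\bigcap_{\square\ni v}H_\square\in\mathcal D.$$
Define two cellular subalgebras of $D$:

- $D_n$, over $V_n$, with fibres $C_{H_n(v)}\otimes Q_n$;
- $D_n'$, for $n\ge2$, over $V_{n-1}\times V_n$, with fibres $C_{H_{n-1}(v)\cap H_n(v')}\otimes Q_n'$.

Both lie in $\mathcal T$ by Lemma 2, and $D_n'\subseteq D_{n-1}\cap D_n$.

Let $M'\subseteq M$ consist of the functions $m$ with $m(t)\in D_n$ for $n<t<n+1$ and $m(n)\in D_n'$ for $n\ge2$. Then $J'=J\cap M'$ is a cellular algebra over $\mathbb R$, with zero fibres for $t\le1$. Thus $J'\in\mathcal T$.

We claim that $\Phi_1$ takes values in the closed subalgebra $M'/J'$ of $M/J$. The elements $a_i\otimes f^2$ span a dense subspace of $C'\otimes S$, and $\Phi_1(a_i\otimes f^2)$ is represented by
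$$m(t)=\beta_{1,t}(f)(a_i\otimes1)\beta_{1,t}(f).$$
Let $n>i$ and $t\in[n,n+1]$. Since $c_n(t)=1$, the value of $\beta_{1,t}(f)(x)$ at $v\in V_n$ is zero unless $\|v-\xi_n(x)\|<1$. So the value of $m(t)$ at $v$ is a section supported in the compact set
$$\{\gamma\in K_n:\|\xi_n(r\gamma)-v\|\le1,\ \|\xi_n(s\gamma)-v\|\le1\}\subseteq H_n(v).$$
Hence $m(t)\in D_n$. At $t=n$ we also have $c_{n-1}(t)=1$, and the same argument gives $m(n)\in D_n'$. Cutting $m$ off for small $t$ proves the claim.

By naturality of boundary morphisms, $\partial_1$ factors through $J'$.

In case (E), $\partial_1$ is invertible by (3). So $C\cong\Sigma(C\otimes S)$ is a retract of $J'$ in E-theory, and $C\in\mathcal T$.

In case (K), $\partial_1=0$. Since $\mathrm{id}_C\otimes\beta$ is a K-theory isomorphism, (3) gives $\iota_*=0$. ∎

### Iteration

Put $\mathcal D_0=\mathcal D$. Let $\mathcal D_{\alpha+1}$ consist of the open subgroupoids that are Bott decomposable over $\mathcal D_\alpha$, and take unions at limit ordinals. Constant maps $\xi$ show that $\mathcal D_\alpha\subseteq\mathcal D_{\alpha+1}$. The chain stabilizes at $\overline{\mathcal D}$.

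Every $\mathcal D_\alpha$ is closed under intersections. Indeed, suppose this holds for $\alpha$, and let $H,H'\in\mathcal D_{\alpha+1}$. For compact $K\subseteq H\cap H'$, take maps $\xi$ for $H$ and $\xi'$ for $H'$, both with tolerance $\varepsilon/2$. Then $(\xi,\xi')$ satisfies (B1) by (1). It satisfies (B2) for $H\cap H'$ because balls in the maximum norm are products of balls.

Now apply Proposition 3 to each $H\in\mathcal D_{\alpha+1}$, with the family $\{H'\in\mathcal D_\alpha:H'\subseteq H\}$. Transfinite induction gives:

$(*)$ *If $G\in\overline{\mathcal D}$ and $C_H\in\mathcal T$ for all $H\in\mathcal D$, then $C_G\in\mathcal T$ (with $C_G$ separable in case (E)).*

### Proof of A(1)

The natural map $\operatorname{Cone}(f)\rtimes_rH\to\operatorname{Cone}(f\rtimes_rH)$ is an isomorphism. It is injective because $\operatorname{Cone}(f)\subseteq A\oplus C([0,1],B)$ and reduced crossed products preserve inclusions. It is surjective because its range contains $\Sigma(B\rtimes_rH)$ and maps onto $A\rtimes_rH$. Apply $(*)$ in case (K) to the $G$-algebra $\operatorname{Cone}(f)$. ∎

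### Proof of A(2)

The first assertion is $(*)$ in case (E).

The separable algebras $B$ such that $E_*(B,N)=0$ for all separable $N$ with $K_*(N)=0$ form a localizing subcategory, and it contains all UCT algebras. For nuclear $B$ we have $E(B,N)=KK(B,N)$, and the vanishing condition is then equivalent to the UCT [Bl, §§23.10, 25.6]. ∎

### Proof of A(3)

We use the following results of Bönicke and Proietti [BP]. For a second countable étale groupoid $G$, let $\mathcal P_G\subseteq KK^G$ be the localizing subcategory generated by the proper algebras. Let $\mathcal N_G$ consist of the objects whose restriction to every proper open subgroupoid is zero. Then each $A$ fits into an exact triangle
$$P\to A\to N\to\Sigma P,\qquad P\in\mathcal P_G,\ N\in\mathcal N_G,$$
which is unique up to isomorphism. The map $K_*(P\rtimes_rG)\to K_*(A\rtimes_rG)$ is the assembly map. So the conjecture for $(G,A)$ says that $K_*(N\rtimes_rG)=0$.

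We check that this triangle restricts to the corresponding triangle for any open subgroupoid $H$. Proper open subgroupoids of $H$ are proper open subgroupoids of $G$, so $N|_H\in\mathcal N_H$.

To show $P|_H\in\mathcal P_H$, it suffices to treat a proper algebra $B$, that is, a $G\ltimes Z$-algebra with $Z$ a proper $G$-space. The groupoid $L=H\ltimes Z|_{H^{(0)}}$ is open in the proper groupoid $G\ltimes Z$, so it is amenable [ADR, §5.1]. By Tu's theorem [Tu], in the form given in [BP], amenability implies $\mathcal P_L=KK^L$. The forgetful functor $KK^L\to KK^H$ preserves triangles, sums and proper algebras. Hence $B|_H\in\mathcal P_H$.

The hypothesis therefore says that $K_*(N\rtimes_rH)=0$ for all $H\in\mathcal D$. Apply $(*)$ to $N$. ∎

## 4. Proof of Theorem B

### Subexponential covers

Let $(H_i)_{i\le N}$ be a $(K,R,m)$-cover. We may assume $R\ge2$, since this is automatic for small $\varepsilon$. Put $\ell=R-1$ and $Z=s(K)$. For $T\subseteq Z$, write $KT=r(K\cap s^{-1}T)$. This set contains $T$, and it is compact if $T$ is.

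Let $T_i=s(K\setminus H_i)$, a compact set. If $K^R\cap s^{-1}(x)\subseteq H_i$, then $x\notin K^\ell T_i$. Indeed, for $\eta\in K^\ell$ with source $x$ and $\gamma\in K$ with source $r(\eta)$, we have $\gamma=(\gamma\eta)\eta^{-1}\in H_i$. So the open sets $Z\setminus K^\ell T_i$ cover $Z$. Shrink them to a closed cover $(Z_i)$.

We construct continuous functions $h_i:Z\to[0,1]$ with
$$h_i|_{T_i}=0,\qquad h_i|_{Z_i}=1,\qquad|h_i(r\gamma)-h_i(s\gamma)|\le2/\ell\quad(\gamma\in K).$$
Put $T^0=T_i$. For $j=1,\dots,\ell$, choose inductively an open set $U^j\supseteq KT^{j-1}$ in $Z$ whose closure $T^j$ misses $K^{\ell-j}Z_i$. This is possible by symmetry of $K$ and normality of $Z$. Let $h_i$ be the average over $j$ of Urysohn functions equal to $0$ on $T^{j-1}$ and to $1$ off $U^j$.

Define the level of $x$ to be the least $j$ with $x\in T^j$, or $\ell+1$ if there is none. A point of level $j$ has $\ell h_i(x)\in[j-1,j]$. The endpoints of an arrow in $K$ have levels differing by at most $1$. This proves the estimate.

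If $h_i(x)>0$, then $K\cap s^{-1}(x)\subseteq H_i$, and in particular $x\in H_i$. So at most $m$ of the numbers $h_i(x)$ are nonzero. Set $p=3\log(2m)>2$ and
$$\xi=5(h_1,\dots,h_N):Z\to\ell_p^N.$$
For $\gamma\in K$ we get
$$\|\xi(r\gamma)-\xi(s\gamma)\|_p\le10(2m)^{1/p}/\ell\le14/\ell.$$

The Mazur map $\mathsf M(v)_i=\operatorname{sgn}(v_i)|v_i|^{p/2}$ is a homeomorphism from the unit ball of $\ell_p^N$ onto the Euclidean unit ball. It is $p/2$-Lipschitz there, since Hölder's inequality gives
$$|D\mathsf M(v)w|^2=(p/2)^2\sum_i|v_i|^{p-2}w_i^2\le(p/2)^2\|w\|_p^2.$$
Composing with the radial retraction onto the unit ball, which is $2$-Lipschitz, gives a $p$-Lipschitz gauge $\psi$. Therefore
$$\omega_\psi(\xi(r\gamma)-\xi(s\gamma))\le14p/\ell\le84\log(2m)/R.$$
By hypothesis this can be made arbitrarily small, which gives (B1).

For (B2), suppose $\xi(x_0)$ lies in a ball $B$ of radius $2$, and choose $i$ with $x_0\in Z_i$. Every $x\in\xi^{-1}(B)$ has $h_i(x)\ge1/5$. So every arrow of $K$ with source in $\xi^{-1}(B)$ belongs to $H_i$. This proves B(1). ∎

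### Sharpness

We use the expander obstruction of [HLS]. Let $Y=\bigsqcup Y_n$ be a sequence of $d$-regular expander graphs, placed at infinite mutual distance. Let $G$ be its coarse groupoid [STY]. Thus $G=\bigcup_k\overline{E_k}$, where $E_k$ is the set of pairs at distance at most $k$, and the unit space is $\beta Y$. The algebra $C_r^*(G)$ is the uniform Roe algebra of $Y$, contained in $\prod_nM_{|Y_n|}$. Let $\mathcal D$ be the family of compact open subgroupoids.

Any compact $K$ lies in some $\overline{E_k}$. Colour $Y$ greedily with $m=(d+1)^{2kR}$ colours so that distinct points of the same colour are more than $2kR$ apart. The $kR$-balls about the points of colour $i$ are disjoint. Let $H_i\in\mathcal D$ be the closure of the equivalence relation whose classes are these balls. The $H_i$ form a $(K,R,m)$-cover with $\log(2m)\le c_KR$.

Let $\pi:C(\beta Y)\to C(\beta Y\setminus Y)$ be restriction, and let $f:c_0(Y)\to\operatorname{Cone}(\pi)$ be the inclusion of its kernel. Crossed products by compact groupoids are exact, so $f$ induces a K-theory isomorphism for every $H\in\mathcal D$.

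Suppose it did so for $G$. Then every class in $K_0(C_r^*(G))$ killed by $\pi\rtimes_rG$ would come from $c_0(Y)\rtimes_rG=\bigoplus_nM_{|Y_n|}$.

Let $e=(e_n)$, where $e_n$ is the projection onto the constant functions on $Y_n$. The spectral gap gives $e\in C_r^*(G)$. The diagonal entries of $e$ tend to zero, so $(\pi\rtimes_rG)(e)=0$ by faithfulness of the conditional expectation. But $e$ has rank sequence $(1,1,\dots)$, so $[e]$ does not come from the direct sum. This proves B(2). ∎

### Amenable principal groupoids

Let $G$ be amenable, principal and étale. Enlarge the given compact set to a relatively compact open set $O=O^{-1}$, and put $K=\overline O$ and $Z=s(K)$. For $\delta>0$, amenability gives $\eta\in C_c(G)_+$ with
$$\sum_{r(g)=x}\eta(g)^2=1\quad(x\in Z),\qquad\sum_{r(g)=r(\gamma)}|\eta(g)-\eta(\gamma^{-1}g)|^2\le\delta^2\quad(\gamma\in K).$$
Put $L=\operatorname{supp}\eta$, $N=LL^{-1}\supseteq Z$ and $L'=L\cup KNL$.

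The nonunits in $L'^{-1}L'$ form a compact set on which $r\ne s$. Take square roots of a sufficiently fine finite partition of unity on $s(L)$. This gives a continuous map $\rho:X\to\mathbb R^n$ such that $|\rho|=1$ on $s(L)$ and $\rho(rg)\perp\rho(sg)$ for every nonunit $g\in L'^{-1}L'$. Define
$$\xi(x)=5\sum_{r(g)=x}\eta(g)\rho(sg).$$

Let $\gamma\in KN$ have both endpoints in $Z$. Then
$$\xi(r\gamma)-\xi(s\gamma)=5\sum_{r(g)=r(\gamma)}\bigl(\eta(g)-\eta(\gamma^{-1}g)\bigr)\rho(sg).$$
The contributing $g$ lie in $L'$, so the vectors $\rho(sg)$ are orthonormal. The difference thus has norm at most $5\delta$ if $\gamma\in K$. This gives (B1) for the Euclidean gauge. If $\gamma\notin N$, the two functions of $g$ have disjoint supports, and the norm is $5\sqrt2>6$.

For $v\in\mathbb R^n$, let $U=\{x\in s(O):|\xi(x)-v|<3\}$. No arrow of $KN\setminus N$ has both endpoints in $U$. By induction on word length, the open subgroupoid generated by the arrows of $O$ with both endpoints in $U$ lies in the compact set $N$. This gives (B2).

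### The free group

Let $K$ consist of the arrows $(h,x)\in F_2\ltimes\widehat{F_2}$ with $|h|\le k$. Take $\delta>0$ with $16/\delta^2\ge k$, and an integer $\ell\ge32/\delta^2$. Choose a finite-index normal subgroup $N$ containing no nontrivial word of length at most $\ell$.

Each $g\in F_2$ traces a path from the identity in the left Cayley graph of $F_2/N$. Let $c(g)\in\{0,1\}^{\mathrm{edges}}$ record how often each edge is traversed, modulo $2$; this is the wall structure of [AGS]. The map $c$ factors through a finite quotient, so it extends continuously to $\widehat{F_2}$.

A reduced word of length at most $\ell$ traverses distinct edges. So the Euclidean-valued map $\xi=\delta c$ satisfies
$$|\xi(hx)-\xi(x)|=\delta\sqrt{|h|}\qquad(|h|\le\ell).$$
This gives (B1) for small $\delta$. For a ball $B$ of radius $2$, it also shows that
$$\{(h,x):|h|\le16/\delta^2,\ \xi(x)\in B,\ \xi(hx)\in B\}$$
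is closed under composition. This set is a compact open subgroupoid, which gives (B2).

The action preserves Haar measure and $F_2$ is not amenable, so the groupoid is not amenable. Finite decomposition complexity over relatively compact subgroupoids implies amenability [GWY, Theorem A.9]. This completes B(3). ∎

## 5. Proof of Theorem C

A Banach space has *Property (H)* if it has increasing finite-dimensional subspaces $W_i$ with dense union, and there is a uniformly continuous map $\phi$ from the unit sphere of $\bigcup W_i$ to Hilbert space with the following property. For each $i$, it maps the sphere of $W_i$ with degree one onto the sphere of a Euclidean subspace of the same dimension. The maps
$$v\mapsto\min(1,\|v\|)\,\phi(v/\|v\|),\qquad 0\mapsto0,$$
are then gauges on the $W_i$ with a common modulus of continuity.

Let $\theta$ be a coarse embedding of a bounded geometry space $Y$ into such a Banach space. The Mayer–Vietoris argument with annuli [WY1, §12.5] reduces the conjecture for $Y$ to the conjecture for subspaces that are coarse disjoint unions of finite sets. So assume that $Y=\bigsqcup Y_n$, with $Y_n$ finite and $\operatorname{dist}(Y_n,Y\setminus Y_n)\to\infty$.

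After a bounded perturbation of $\theta$, and adding a factor $\mathbb R$ if necessary, $\theta(Y_n)$ lies in an even-dimensional gauged space $(V_n,\psi_n)$. The $\psi_n$ have a common modulus of continuity. Let $p_n,q_n$ be given by Lemma 1(a).

### The obstruction group

Represent $C_0$ of the Rips complex $P_d(Y)$ on $\ell^2(\text{rational points of }P_d(Y))\otimes\ell^2$. Assign to each rational point a vertex of the smallest simplex containing it, independently of $d$. Let $\chi_y$ be the projection corresponding to the points assigned to $y$. An operator $a$ has *propagation at most $R$* if $\chi_ya\chi_{y'}=0$ whenever $\operatorname{dist}(y,y')>R$.

Let $D_d(Y)$ be the closure of the finite-propagation operators that commute with $C_0(P_d(Y))$ modulo compacts. Extension by zero gives $D_d(Y)\subseteq D_{d'}(Y)$ for $d\le d'$. We use two standard consequences of Paschke duality [HR, Chapters 5 and 12].

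- The coarse Baum–Connes conjecture for $Y$ is equivalent to $\varinjlim_dK_*(D_d(Y))=0$.
- If $T\subseteq Y$ has diameter at most $d$, the corner $D(T)\subseteq D_d(Y)$ of operators supported on the simplex spanned by $T$ has zero K-theory. Its K-theory is the reduced K-homology of that simplex, shifted by one.

For a sequence $F=(F_n)$ of nuclear C\*-algebras, let $\mathcal Q_d[F]$ be the closure of the sequences of uniformly bounded propagation in
$$\prod_n\bigl(D_d(Y_n)\otimes F_n\bigr)\Big/\bigoplus_n\bigl(D_d(Y_n)\otimes F_n\bigr).$$
Write $\mathcal Q_d=\mathcal Q_d[\mathbb C]$. This is the quotient of $D_d(Y)$ by the closure of $\bigcup_mD_d(Y_1\cup\dots\cup Y_m)$. The K-theory of that ideal vanishes in the limit over $d$, since every finite set eventually spans a simplex. It therefore suffices to prove $\varinjlim_dK_*(\mathcal Q_d)=0$.

To treat both degrees at once, let $L=C(\mathbb T,M_m)$ and let $1+a$ be a unitary in $L\otimes\mathcal Q_d$. We show that its $K_1$-class vanishes in $L\otimes\mathcal Q_{d'}$ for some $d'\ge d$.

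### Choices

Put $\eta=1/100$. Choose $a'$ with $\|a-a'\|<\eta$, represented by a finite sum of elementary tensors whose second factors are sequences of propagation at most $R$. Bounded geometry and the Schur test give a constant $c$ such that
$$\Bigl\|\Bigl[\sum_y\chi_y\otimes e_y,\ a'\Bigr]\Bigr\|\le c\sup_{\operatorname{dist}(y,y')\le R}\|e_y-e_{y'}\|$$
for every bounded family of coefficients $e_y$.

Let $\xi$ be a positive multiple of $\theta$ so small that
$$2c\,\omega_{\psi_n}(\xi(y)-\xi(y'))\le\eta\qquad(y,y'\in Y_n,\ \operatorname{dist}(y,y')\le R).$$
Since $\xi$ is a coarse embedding, there is $d'\ge d$ such that the $(2R+d)$-neighbourhood of the $\xi$-preimage of any ball of radius $2$ has diameter at most $d'$.

Let $\mathcal K$ denote the compact operators, and put $F_n=C(V_n^+,\mathcal K)$. The algebra $\mathcal Q_{d'}$ acts on $\mathcal Q_{d'}[F]$ by multipliers. If a projection $e\in\mathcal Q_{d'}[F]$ satisfies $\|[e,a]\|\le3\eta$, then $1+eae$ is invertible, with inverse of norm less than $2$. Write
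$$\langle e\rangle=[1+eae]\in K_1(L\otimes\mathcal Q_{d'}[F]).$$
This class is additive under block sums in the $\mathcal K$-factor. It is invariant under conjugation by sequences of unitaries acting on that factor.

For $\mu\in[0,1]$ put
$$p_n^\mu=\sum_{y\in Y_n}\chi_y\otimes\tau_{\mu\xi(y)}p_n,\qquad p^\mu=(p_n^\mu)_n,\qquad q=(1\otimes q_n)_n.$$
These projections commute with $a'$ up to $\eta$, hence with $a$ up to $3\eta$. The same holds for sequences of finite block sums of the $p_n^\mu$, with arbitrary values of $\mu$.

### Step 1: $\langle p^1\rangle=\langle q\rangle$

The element $1+qaq$ is unitary. So $\langle p^1\rangle-\langle q\rangle$ is represented by
$$(1+p^1ap^1)(1+qa^*q)=1+(p^1ap^1-qaq)(1+qa^*q).$$
Replacing $a$ by $a'$ on the right changes this by less than $7\eta$. The same class is therefore represented by the invertible element
$$z=1+\bigl((p^1-q)a'p^1+qa'(p^1-q)\bigr)(1+qa'^*q).$$

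Cubulate $V_n$ by cubes of diameter at most $1$. Let $T_\square$ be the $(2R+d)$-neighbourhood in $Y_n$ of $\{y\in Y_n:\operatorname{dist}(\xi(y),\square)\le1\}$. Put $T_n(v)=\bigcap_{\square\ni v}T_\square$. These sets have diameter at most $d'$. Let $B_n$ be the cellular algebra over $V_n$ with fibres $D(T_n(v))\otimes\mathcal K$.

By Lemma 2, $K_*(B_n)=0$. The $B_n$ are stable, and K-theory commutes with products of stable algebras [WY1, §2.7]. Thus the subalgebra
$$B=\prod B_n\Big/\bigoplus B_n\subseteq\mathcal Q_{d'}[F]$$
has zero K-theory, and so does $L\otimes B$.

At $v\in V_n$, the operator $p_n^1-1\otimes q_n$ involves only those $\chi_y$ with $\|\xi(y)-v\|<1$. The element $a'$ has propagation at most $R$ and is supported on $P_d(Y)$. Hence $z-1\in L\otimes B$. By spectral permanence $z$ is invertible in the unitization of $L\otimes B$, so $[z]=0$.

### Step 2: $\langle p^0\rangle=\langle p^1\rangle$

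The paths $\mu\mapsto p_n^\mu$ are continuous but need not be equicontinuous in $n$. We use a stacking argument, as in [WY1, Chapter 12]. Choose integers $l_n$ with $\|p_n^{(i+1)/l_n}-p_n^{i/l_n}\|\le1/n$ for all $i<l_n$. Then
$$\Bigl(\bigoplus_{i=0}^{l_n-1}p_n^{i/l_n}\Bigr)_n=\Bigl(\bigoplus_{i=1}^{l_n}p_n^{i/l_n}\Bigr)_n\quad\text{in }\mathcal Q_{d'}[F].$$
Apply $\langle\cdot\rangle$ and cancel the class of the common summand $\bigl(\bigoplus_{i=1}^{l_n-1}p_n^{i/l_n}\bigr)_n$.

### Step 3: removing the Bott element

Steps 1 and 2 give $\langle p^0\rangle=\langle q\rangle$. This equality already holds in $K_1(L\otimes\mathcal Q')$ for some separable subalgebra $\mathcal Q'\subseteq\mathcal Q_{d'}[F]$.

Voiculescu's almost commuting unitaries give asymptotically multiplicative unital completely positive maps $C(\mathbb T^2)\to M_N$ that send the Bott class to $\pm1$ [Lo]. Take tensor powers, and compose with pullback along a map $\mathbb T^{\dim V_n}\to V_n^+$ of degree $\pm1$, with the appropriate sign. For each fixed $n$, this gives asymptotically multiplicative unital completely positive maps from $C(V_n^+)$ to matrix algebras that send $[p_n]-[q_n]$ to $1$.

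For each $n$, choose one such map $\alpha_n$ with two further properties:

- $\alpha_n(p_n)$ is within $1/n$ of a projection $\tilde p_n$ whose rank is one more than that of $\tilde q_n=\alpha_n(q_n)$;
- $\mathrm{id}\otimes\alpha_n\otimes\mathrm{id}_{\mathcal K}$ is multiplicative up to $1/n$ on the $n$-th coordinates of fixed lifts of the first $n$ terms of a dense sequence in $\mathcal Q'$.

These maps are contractive and do not increase propagation. They therefore induce a $*$-homomorphism $\mathcal Q'\to\mathcal Q_{d'}[\mathcal K]$. Applying it gives
$$[1+a\otimes(\tilde p_n)_n]=[1+a\otimes(\tilde q_n)_n].$$
Each $\tilde p_n$ is unitarily equivalent to $\tilde q_n\oplus e$, where $e$ is a fixed rank-one projection. Cancelling gives $[1+a\otimes e]=0$.

Finally, a unitary $\ell^2\otimes\ell^2\cong\ell^2$ gives a $*$-homomorphism $\mathcal Q_{d'}[\mathcal K]\to\mathcal Q_{d'}$. It sends $a\otimes e$ to $UaU^*$, where $U\in\mathcal Q_{d'}$ is an isometry acting on the $\ell^2$-factor. Conjugation by an isometry induces the identity on K-theory. Hence $[1+a]=0$ in $K_1(L\otimes\mathcal Q_{d'})$. ∎
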